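\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Oc}{\mathcal O}
\newcommand{\F}{\mathcal F}
\newcommand{\K}{\mathcal K}
\newcommand{\Y}{\mathcal Y}
\newcommand{\Xo}{X^\circ}
\newcommand{\Bo}{B^\circ}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ord}{ord}

\begin{document}
\title[Reid's conjecture for elliptic Calabi--Yau threefolds]{REID'S CONJECTURE \\ FOR ELLIPTIC CALABI--YAU THREEFOLDS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{14J32, 14J27, 14D07, 32Q25}
\keywords{Calabi--Yau threefolds, elliptic fibrations, conifold transitions}

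\begin{abstract}
Let $X$ be a simply connected Calabi--Yau threefold carrying a non-isotrivial elliptic fibration with a rational section. We prove that $H_2(X,\Z)$ is generated by pairwise disjoint smooth rational curves with normal bundle $\Oc(-1)\oplus\Oc(-1)$. Consequently $X$ has a conifold transition to a connected sum of copies of $S^3\times S^3$, as conjectured by Reid.

No condition is imposed on the base or on the singular fibres, and $X$ need not be deformed.
\end{abstract}
\maketitle

\section{Introduction}
According to a conjecture of Reid \cite{R}, every simply connected Calabi--Yau threefold should be linked, possibly after deformations and flops, to a complex manifold of a very simple topological type. One would like to find disjoint \emph{$(-1,-1)$-curves}, that is, smooth rational curves with normal bundle $\Oc(-1)\oplus\Oc(-1)$, whose classes generate the second homology group. Contracting them and smoothing the resulting nodes then produces a complex structure with trivial canonical bundle on a connected sum of copies of $S^3\times S^3$.

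The smoothing step is provided by theorems of Friedman and Tian \cite{F1,F2,T}, so the difficulty lies in finding the curves. They were constructed by Clemens on the general quintic \cite{Cl}, and other explicit families have been treated since, cf.~e.g.~\cite{F2,LT}.

Here we find the curves on every simply connected Calabi--Yau threefold $X$ which has a non-isotrivial elliptic fibration with a rational section. More precisely, the $(-1,-1)$-curves disjoint from any given curve generate $H_2(X,\Z)$, torsion included (Theorem \ref{main}). Hence $X$ has a conifold transition to the connected sum of $k$ copies of $S^3\times S^3$ for every sufficiently large $k$ (Theorem \ref{reid}). The base may be singular, and the fibres may be non-reduced or two-dimensional. Elliptic fibrations occur on most of the Calabi--Yau threefolds in the standard lists \cite{AGGL,HT}.

The curves will be sections of the elliptic surfaces $Y$ lying over rational curves $\gamma$ in the base. Since $K_X$ is trivial, $\gamma$ has exactly $p_g(Y)$ moduli, which is the number of conditions for a class on $Y$ to be algebraic. Green's criterion \cite{CHM} then yields many sections, as soon as a certain bilinear form is nondegenerate. Voisin used this criterion for ample surfaces in Calabi--Yau threefolds \cite{V1,V2}, and obtained in this way the integral Hodge conjecture, without control on the genus of the curves. The description of rational curves on Weierstrass threefolds by Noether--Lefschetz loci is the basis of Greer's enumerative results \cite{Gre}. The rank one tensors that we use to prove nondegeneracy are, at smooth fibres, those of Shepherd-Barron \cite{SB}.

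Two further points have to be settled. First, $\gamma$ has nodes, so that a section is a priori only immersed in $X$. We show that the condition for a double point, or for meeting a given curve, is that a \emph{nonlinear} homogeneous function of the class of the section take an integer value, up to a term of degree zero. This cannot happen at all lattice points. Secondly, sections over curves transversal to the discriminant miss the multiple components of the fibres, so in general they do not span $H_2(X,\Z)$. We therefore allow $\gamma$ to be tangent to the discriminant, and compare different patterns of tangency topologically.

Section 2 supplies the rational curves in the base, and Section 3 studies the elliptic surfaces over them. The $(-1,-1)$-curves are constructed in Section 4, and their classes are shown to generate in Section 5. Section 6 deals with conifold transitions. The reduction to a convenient birational model is carried out in the Appendix.

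\section{Rational curves in the base}
Throughout, $X$ is a smooth, projective, simply connected complex threefold with a nowhere vanishing holomorphic $3$-form $\Omega$. We assume that $X$ has a surjective morphism to a normal projective surface $S$ whose generic fibre is a smooth curve of genus one with a $\C(S)$-rational point, and that the invariant $j\in\C(S)$ is not constant.

\smallskip
{\it A good model.} The following statement belongs to the theory of Nakayama and Grassi \cite{N,Gra}. A proof is given in the Appendix.

\begin{prop}\label{model}
There exist a smooth projective rational surface $B$ birational to $S$, and a Weierstrass equation
$$y^2=x^3+a_4x+a_6\,,\qquad a_i\in H^0(B,-iK_B)\,,$$
of the generic fibre which is minimal along every curve of $B$, with the following property. Over the complement $\Bo$ of a finite set, the Weierstrass model has a crepant resolution $\pi\colon\Xo\to\Bo$ with one-dimensional fibres, and $X$ and $\Xo$ are isomorphic outside closed subsets of dimension at most one.
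\end{prop}

In particular $H_2(\Xo,\Z)=H_2(X,\Z)$ and $H_2(\Bo,\Z)=H_2(B,\Z)$. Let $o\colon\Bo\to\Xo$ be the zero section, $\Delta\subset B$ the reduced discriminant, $U=\Bo\setminus\Delta$, and $X_U=\pi^{-1}(U)$. Let $\Delta^h$ be the union of the components of $\Delta$ on which $j$ is not constant; the fibres over it are of type $I_0^*$. The level curves of $j$ define a foliation $\F$, given by a section $\vartheta$ of $\Omega^1_B\otimes N_\F$ with isolated zeros.

A point of $\pi^{-1}(\Delta)$ is called \emph{regular of multiplicity $m$} if in suitable local coordinates
\begin{equation}\label{e:local}
\pi(y,z,u)=(t,z)=(y^m,z)\,,\qquad \Delta=\{t=0\}\,.
\end{equation}
We fix a closed algebraic subset $A\subset\Xo$ of dimension at most one. After removing finitely many more points from $\Bo$, we may assume the following.
\begin{itemize}
\item[--] $\Delta\cap\Bo$ is smooth, and near it $a_4$, $a_6$ and $4a_4^3+27a_6^2$ are units times powers of a local equation of $\Delta$.
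\item[--] The preimage of every germ of curve transversal to $\Delta$ is a smooth, relatively minimal elliptic surface.
\item[--] The regular points are dense in each singular fibre, and form a topological fibre bundle over each component of $\Delta\cap\Bo$.
\item[--] $\vartheta$ has no zeros in $\Bo$, and on $\Delta^h\cap\Bo$ the function $j$ has nonzero derivative and avoids $0$, $1728$ and $\infty$.
\item[--] $A$ meets each fibre of $\pi$ in a finite set.
\end{itemize}

\smallskip
{\it Very free curves.} A morphism $\gamma\colon\PP^1\to B$ is free (very free) if $\gamma^*T_B$ is nef (ample). A tree of free curves, one of which is very free, can be smoothed to a very free curve, which approximates the components away from the nodes \cite[II.7]{Ko}.

The classes of very free curves generate $H_2(B,\Z)$. This is clear for $\PP^2$ and the Hirzebruch surfaces. It is preserved by blowing up a point: identify the point with the origin of a chart $\mathbb A^2$, and add the strict transform of the graph of a general cubic polynomial vanishing at $0$.

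We set
$$K_\F=K_B+N_\F\,,\qquad G=K_\F+\Delta^h\,.$$

\begin{lemma}\label{positive}
There is a very free curve $\gamma$ with $G\cdot\gamma>0$.
\end{lemma}
\begin{proof}
Let $\Gamma$ be a component of a general level curve of $j$. Suppose first that $\Gamma$ is not rational. By Miyaoka's theorem \cite[Ch.~7]{Br}, a foliation whose canonical class is negative on an ample class has rational leaves. So $K_\F$ is pseudoeffective. It is not zero, for otherwise a vector field would be tangent to $\F$, and $\Gamma$ would be an orbit closure of a connected linear algebraic group. Thus $G$ is pseudoeffective and nonzero. Since very free curves are nef and span $H_2(B,\Z)$, one of them is positive on $G$.

Suppose now that $\Gamma$ is rational. Let $k$ be the number of points of its normalization which lie over $\Delta^h$ or over a zero of $\vartheta$. Local generators of $\F$ lift to vector fields on the normalization, and these vanish over the zeros of $\vartheta$. Hence $G\cdot\Gamma\ge k-2$. Away from these $k$ points $\Gamma$ lies in $U$. If $k\le2$, the elliptic fibration over $\Gamma$ is smooth with constant $j$ over $\C^*$, so it is trivialized by a finite \'etale cover of $\C^*$. Then $X$ is uniruled, which is absurd. So $G\cdot\Gamma>0$. As $\Gamma$ is free, it is enough to attach many copies of it to a very free curve, and to smooth.
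\end{proof}

We say that a very free curve $\gamma\colon\PP^1\to\Bo$ is \emph{basic} if it is transversal to $\Delta$ and meets every component of $\Delta$, if $G\cdot\gamma>0$, and if
\begin{equation}\label{e:pi1}
\pi_1(\gamma^{-1}(U))\to\pi_1(U)\quad\text{is surjective.}
\end{equation}
(Curves satisfying (\ref{e:pi1}) were constructed in much greater generality by Koll\'ar \cite{Ko2}.)

\begin{lemma}\label{basic}
The classes of basic curves generate $H_2(B,\Z)$.
\end{lemma}
\begin{proof}
Identify a dense open subset of $U$ with an open subset of $\PP^2$. By Zariski's theorem a general line gives a very free curve on $B$ satisfying (\ref{e:pi1}). This condition is witnessed by finitely many loops, so it survives small deformations and smoothings. Attaching enough further curves, and using Lemma \ref{positive}, we obtain a basic curve $\gamma$. If $\delta$ is very free, the classes $n\gamma$ and $n\gamma+\delta$ contain basic curves for large $n$.
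\end{proof}

\smallskip
{\it Admissible curves.} Let $\gamma\colon\PP^1\to\Bo$ be an immersion whose image is not contained in $\Delta$. We write
$$\gamma^*\Delta=\sum m_x\,x\,,\qquad d=-K_B\cdot\gamma-\sum(m_x-1)\,,$$
where both sums run over $\gamma^{-1}(\Delta)$. A point $r\in\PP^1$ is called \emph{critical} in either of the following cases:
\begin{itemize}
\item[(I)] $\gamma(r)$ is a point of $U$ at which $j\ne0,1728$ and $dj\ne0$, and the derivative of $j\circ\gamma$ vanishes at $r$;
\item[(II)] $\gamma$ crosses $\Delta^h$ transversally at $r$.
\end{itemize}

\begin{defin}\label{adm}
The immersion $\gamma$ is \emph{admissible} if
\begin{itemize}
\item[1.] it is birational onto its image, whose only singularities are nodes lying in $U$;
\item[2.] for each $x\in\gamma^{-1}(\Delta)$ the fibre $\pi^{-1}(\gamma(x))$ has a component of multiplicity $m_x$;
\item[3.] $j\circ\gamma$ is not constant, $d\ge4$, and there are at least $d+5$ critical points.
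\end{itemize}
\end{defin}

The deformations of $\gamma$ which preserve the contact orders $m_x$, taken up to reparametrization, are governed by the subsheaf
$$N'=N_\gamma\Big(-\sum(m_x-1)\,x\Big)\simeq\Oc_{\PP^1}(d-2)$$
of the normal bundle. Since $H^1(N')=0$, they form a smooth algebraic family of dimension $d-1$, with tangent space $H^0(N')$. Admissibility is an open condition in it. \emph{Admissible curves will always be taken general in their family.} By generic smoothness, the finitely many objects attached to them below then vary in smooth, equisingular families.

\begin{lemma}\label{supply}
Let $\gamma$ be basic, with $\gamma(0)=b\in\Delta$ and $\gamma(\infty)\in U$. Fix $n\ge1$ and $k\ge0$. For every sufficiently large $e$ there is a polynomial $\varphi$ of degree $e$ such that $\gamma_0=\gamma\circ\varphi$ has the following properties.
\begin{itemize}
\item[1.] $\gamma_0$ satisfies $(\ref{e:pi1})$. It has contact of order $n$ with $\Delta$ at $k$ points $y_1,\dots,y_k$ mapping to $b$, and is transversal to $\Delta$ elsewhere.
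\item[2.] Given $k$ partitions of $n$ whose parts are multiplicities of components of $\pi^{-1}(b)$, there are admissible curves arbitrarily close to $\gamma_0$ whose contact orders near $y_i$ are the parts of the $i$-th partition.
\end{itemize}
\end{lemma}
\begin{proof}
Take a general multiple of a polynomial with $k$ zeros of order $n$ and all other zeros simple. Since $\varphi$ is totally ramified over $\infty$, it factors through no nontrivial \'etale cover of $\gamma^{-1}(U)$. This proves 1.

Both summands of $\gamma_0^*T_B$ have degree at least $e$. So, near $\gamma_0$, evaluation on any subscheme of $\PP^1$ of length at most $e+1$ is a submersion on $\operatorname{Hom}(\PP^1,B)$. In particular we can prescribe the intersection divisor with $\Delta$ near the points $y_i$, and we prescribe it according to the partitions. For large $e$ we can in addition move freely the $2$-jets at any three other points, as well as the unconstrained part of the $m_x$-jet at each prescribed point $x$.

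By a dimension count, a general such curve $\gamma'$ is an immersion satisfying 1 and 2 of Definition \ref{adm}. Moreover, away from the prescribed points, the zeros of ${\gamma'}^*\vartheta$ are simple and avoid any given curve of $B$, so they are critical points of type (I). The divisor of ${\gamma'}^*\vartheta$ has degree $N_\F\cdot\gamma'-2$. A prescribed point $x$ contributes $m_x-1$ to it if $\gamma'(x)\notin\Delta^h$, and nothing otherwise; in the latter case it contributes $m_x$ to $\Delta^h\cdot\gamma'$. The number of critical points is therefore at least
$$N_\F\cdot\gamma'-2+\Delta^h\cdot\gamma'-nk\ \ge\ d+e\,(G\cdot\gamma)-2-nk\,.$$
For large $e$ this is at least $d+5$, and $d\ge4$.
\end{proof}

Taking $k=0$ and two consecutive values of $e$, we see that \emph{the curves which are both basic and admissible generate $H_2(B,\Z)$.}

\section{The associated elliptic surfaces}
Let $\gamma$ be admissible, and let $\rho\colon Y\to\PP^1$ be the relatively minimal model of $\PP^1\times_{\Bo}\Xo$. We denote by $O$ its zero section, by $f$ the class of a fibre, and by $\iota\colon Y\dashrightarrow\Xo$ the natural map. Since $\iota$ is defined outside a finite set, it induces
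$$\iota_*\colon H_2(Y,\Z)\to H_2(\Xo,\Z)\,.$$
It is an immersion away from the fibres over the points with $m_x>1$.

\begin{lemma}\label{surface}
The surface $Y$ is simply connected, $R^1\rho_*\Oc_Y\simeq\Oc(-d)$, and $K_Y\simeq\rho^*\Oc(d-2)$. Each branch of $\PP^1\times_{\Bo}\Xo$ through a regular point of multiplicity $m_x$ over $x$ is an open subset of $Y$, on which $\rho$ is smooth and $\iota$ is an immersion.
\end{lemma}
\begin{proof}
Put $m=m_x$. Let $s$ be a coordinate at $x$ with $t\circ\gamma=s^m$. By (\ref{e:local}) the branches are given by $y=\zeta s$ with $\zeta^m=1$, and have coordinates $(s,u)$. They are smooth over $\PP^1$, so they map to the N\'eron model, which is the smooth locus of $\rho$.

The relative differential $\alpha$ of the Weierstrass equation is a unit times $\Omega/(dt\wedge dz)$. It therefore has order $1-m$ along $s=0$ on a branch. The N\'eron differential is $s^h\alpha$, where
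$$h=\min\big(\lfloor m\ord_\Delta(a_4)/4\rfloor,\ \lfloor m\ord_\Delta(a_6)/6\rfloor\big)\,.$$
It is regular on the branch, so $h\ge m-1$; and $h\le m-1$ because the equation is minimal along $\Delta$. Hence $h=m-1$, and the map to the N\'eron model is \'etale. Being birational, it is an open immersion. The fundamental line bundle of $Y$ has degree $-K_B\cdot\gamma-\sum(m_x-1)=d$, and the other assertions follow \cite{SS}.
\end{proof}

\smallskip
{\it Numerical sections.} A component of a fibre of $\rho$ is called \emph{regular} if it meets one of the branches in Lemma \ref{surface}. It then has multiplicity one, and all but finitely many of its points lie on such branches. If $m_x=1$, every component of multiplicity one over $x$ is regular.

\begin{defin}
A class $\sigma\in H_2(Y,\Z)=H^2(Y,\Z)$ is a \emph{numerical section} if $\sigma^2=-d$ and if, over each $x\in\gamma^{-1}(\Delta)$, it has intersection number $1$ with one regular component and $0$ with all other components.
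\end{defin}

\begin{lemma}\label{numerical}
\begin{itemize}
\item[1.] A numerical section of type $(1,1)$ is the class of a section.
\item[2.] If $\gamma$ is transversal to $\Delta$, numerical sections and fibre components generate $H_2(Y,\Z)$.
\item[3.] Let $s\colon\PP^1\to\Xo$ be a continuous lift of $\gamma$ such that $s(x)$ is regular of multiplicity $m_x$ for all $x\in\gamma^{-1}(\Delta)$. Then $[s]=\iota_*\sigma$ for a numerical section $\sigma$.
\end{itemize}
\end{lemma}
\begin{proof}
The components of multiplicity one of a fibre correspond bijectively to the elements of the discriminant group of its root lattice \cite{SS}. So every class of fibre degree one is congruent, modulo vertical classes, to a unique class of square $-d$ which is nonnegative on all fibre components. This gives 2. It also gives 1, because a divisor of fibre degree one is congruent to a section.

In case 3 the lift stays on a single branch near each $x$, so it defines a continuous section of the smooth locus of $\rho$. There the vertical tangent bundle is $\rho^*\Oc(-d)$, so the section has square $-d$.
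\end{proof}

\smallskip
{\it Variation of the periods.} Let $T$ be a small ball around $\gamma$ in its family, and let $\Y\to T$ be the family of the surfaces $Y_\tau$. We identify their cohomology groups. Both the tangent space to $T$ and $H^0(K_Y)$ are isomorphic to $H^0(\PP^1,\Oc(d-2))$. We regard a tangent vector $v$ and a $2$-form $w$ as polynomials in this way, and similarly for $2$-forms with poles along fibres. If $\kappa(v)$ is the Kodaira--Spencer class, the $(1,1)$-part of the Gauss--Manin derivative $\nabla_vw$ is $\kappa(v)\lrcorner\, w$.

\begin{lemma}\label{local}
Let $r$ be a critical point and $Y_{(r)}$ the preimage of a small disc around $r$. There is a linear form $\psi_r$ on $H^1(Y_{(r)},\Omega^1_Y)$ such that, in suitable trivializations,
$$\psi_r(\kappa(v)\lrcorner\, w)=v(r)\,w(r)$$
for all tangent vectors $v$ and all holomorphic $2$-forms $w$ on $Y_{(r)}$.
\end{lemma}
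\begin{proof}
On $Y_{(r)}$ there is a nowhere vanishing $2$-form, and every other $2$-form is its product with a function $g$ on the disc. It is thus enough to find a linear form on $H^1(Y_{(r)},T_Y)$ sending $g\,\kappa(v)$ to $g(r)v(r)$.

Let $r$ be of type (I), with fibre $E$. The Kodaira--Spencer map $\theta\colon T_{\gamma(r)}B\to H^1(E,T_E)$ of $\pi$ is a nonzero multiple of $dj$. It vanishes on the tangent line to $\gamma$, so $T_Y|_E$ splits as $T_E\oplus\Oc_E$. The restriction of $\kappa(v)$ to $E$ is the image of $\theta(v(r))\in H^1(E,T_E)$. We take the restriction to $E$, followed by the projection to $H^1(E,T_E)$.

Let $r$ be of type (II), let $D$ be the reduced fibre, and let $\Theta$ be its central component. The class $\kappa(v)$ lies in $H^1(Y_{(r)},T_Y(-\log D))$. This group injects into $H^1(Y_{(r)},T_Y)$, because the components of $D$ have negative normal bundles. Restriction to $\Theta$ maps it to the one-dimensional space of deformations of $\Theta$ with its four marked points, compatibly with multiplication by functions. The cross-ratio of these points is locally equivalent to the value of $j$ at the point where $\gamma$ crosses $\Delta^h$. This point moves along $\Delta^h$ with velocity a nonzero multiple of $v(r)$. So the restriction has the required property, and we extend it linearly in any way.
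\end{proof}

Let $M\subset H^2(Y,\Z)$ be the orthogonal complement of $O$ and of all the fibre components. It is an even nondegenerate lattice, and a sub-Hodge structure containing $H^{2,0}(Y_\tau)$ for every $\tau$. For a class $\mu$ of type $(1,1)$ we consider the bilinear form
$$q_\mu(v,w)=\langle\kappa(v)\lrcorner\, w,\mu\rangle\,,\qquad w\in H^0(K_Y)\,.$$
It is the first order obstruction for $\mu$ to remain of type $(1,1)$, and it depends only on the projection of $\mu$ to $M_\C$.

\begin{prop}\label{cone}
There exist an open convex cone $\K\subset M_\R$ and a real analytic submersion $\tau\colon\K\to T$, homogeneous of degree zero, such that each $\mu\in\K$ is of type $(1,1)$ on $Y_{\tau(\mu)}$, with $q_\mu$ nondegenerate. Each fibre of $\tau$ is open in the corresponding space of real $(1,1)$-classes of $M$.
\end{prop}
\begin{proof}
Choose $d-1$ critical points $r$. By Serre duality, $\sum\psi_r$ is the pairing with a class in $H^{1,1}(Y)$. Its bilinear form is $\sum v(r)w(r)$, which is nondegenerate on polynomials of degree $d-2$. Nondegeneracy is a Zariski open condition, so it holds for some real $(1,1)$-class $\mu_0\in M_\R$.

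We now apply Green's argument. The pairs $(\tau,\mu)$ with $\mu\in M_\R$ of type $(1,1)$ on $Y_\tau$ form a real vector bundle over $T$. It is defined by $d-1$ equations $\langle\mu,w_\tau\rangle=0$, which are holomorphic in $\tau$, with Jacobian matrix $q_\mu$. So its projection to $M_\R$ is invertible near $\mu_0$.
\end{proof}

\section{Construction of the rigid curves}
\begin{thm}\label{realize}
Let $\gamma$ be admissible, $\sigma$ a numerical section, and $\ell$ a positive integer. There is a $(-1,-1)$-curve $C\subset\Xo\setminus A$ such that
$$[C]-\iota_*\sigma\in\ell\,H_2(\Xo,\Z)\,.$$
\end{thm}

We first produce many candidates for $C$, and then show that one of them is embedded and misses $A$.

\smallskip
{\it Immersed curves.} Let $\sigma_M\in M_\Q$ be the orthogonal projection of $\sigma$. Take $\mu=\sigma_M+\nu\in\K$ with $\nu\in\ell M$. The class
$$\sigma+\nu-(\sigma\cdot\nu+\tfrac12\nu^2)\,f$$
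is a numerical section. It is congruent to $\sigma$ modulo $\ell$, and its projection to $M_\Q$ is $\mu$. By Proposition \ref{cone} and Lemma \ref{numerical} it is the class of a section $C_\mu\subset Y_{\tau(\mu)}$.

Let $\Sigma\subset Y$ be the set of those points of the smooth fibres and of the regular components at which $\rho$ is smooth, and which either lie over $\gamma^{-1}(\Delta)$ outside the branches of Lemma \ref{surface}, or are mapped into $A$. This set is finite, and its points vary holomorphically with $\tau$. We say that $\mu$ is \emph{good} if
\begin{itemize}
\item[(a)] $C_\mu$ contains no point of $\Sigma$;
\item[(b)] $\iota(C_\mu(x))\ne\iota(C_\mu(x'))$ whenever $x,x'$ are the two preimages of a node.
\end{itemize}

\begin{lemma}\label{rigid}
If $\mu$ is good, $\iota(C_\mu)$ satisfies the conclusion of Theorem \ref{realize}.
\end{lemma}
\begin{proof}
Write $C=C_\mu$ and $Y=Y_{\tau(\mu)}$. By (a) and (b), the map $\iota$ is an immersion near $C$ and embeds $C$ in $\Xo\setminus A$. Only the normal bundle remains to be computed. It sits in an exact sequence
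$$0\to N_{C/Y}\simeq\Oc(-d)\to N_{C/\Xo}\to K_Y|_C\simeq\Oc(d-2)\to0\,.$$
The natural map from the tangent space of $T$ to $H^0(K_Y|_C)$ is injective, since its composition with the map to $H^0(N_\gamma)$ is. By dimension it is bijective.

Hence a section of $N_{C/\Xo}$ determines a tangent vector $v$ to $T$, and a first order deformation of $C$ in $\Y$ lying over $v$. Then $q_\mu(v,\cdot)=0$, so $v=0$, and the section lies in $H^0(N_{C/Y})=0$. A rank two bundle of degree $-2$ on $\PP^1$ with no sections is $\Oc(-1)\oplus\Oc(-1)$.
\end{proof}

\smallskip
{\it Periods of meromorphic forms.} To each of the finitely many conditions in (a) and (b) we attach a divisor $F\subset Y_\tau$ and a form $w_\tau\in H^0(K_{Y_\tau}(F))$, holomorphic in $\tau$. In case (a), $F$ is the full fibre through the point of $\Sigma$, and $w_\tau$ has nonzero residue in $H^0(\omega_F)$. In case (b), $F$ is the sum of the fibres over $x$ and $x'$, which are identified by $\iota$, and $w_\tau$ has opposite nonzero residues on them. Such forms exist because $H^1(K_Y)=0$.

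The classes in $M$ restrict to zero on $F$. So the sequence
$$0\to H^1(F,\Z)\to H^2(Y,F;\Z)=H_2(Y\setminus F,\Z)\to H^2(Y,\Z)\to H^2(F,\Z)$$
allows us to choose a lift $z\colon M\to H_2(Y\setminus F,\Z)$. We extend it linearly and set
$$h(\tau,\mu)=\int_{z(\mu)}w_\tau\,.$$
The periods of $w_\tau$ over $H^1(F,\Z)$ form a discrete subgroup $\Pi_\tau\subset\C$, of rank $2$, $1$ or $0$ according as the fibre is smooth, multiplicative or additive. We complete a flat basis of $\Pi_\tau$ to a real basis $p_1(\tau),p_2(\tau)$ of $\C$ which is holomorphic in $\tau$. (In rank one take $p_2=ip_1$, and in rank zero take $1,i$.)

If a line bundle $\mathcal L$ on $Y_\tau$ has its class in $M$, then $\mathcal L|_F\in H^1(\Oc_F)/H^1(F,\Z)$. Comparing the exponential sequences of $Y$ and $F$, one finds that the image of $z(c_1\mathcal L)$ in $H^2(\Oc_Y(-F))$ is the coboundary of a logarithm of $\mathcal L|_F$. By Serre duality we obtain, up to a universal constant, the usual period formula (cf.~\cite{Ca})
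\begin{equation}\label{e:AJ}
h(\tau,c_1\mathcal L)\equiv\langle\mathcal L|_F,\operatorname{res}w_\tau\rangle\pmod{\Pi_\tau}\,.
\end{equation}

There is an integer $e>0$, independent of $\nu$, such that $e\mu\in M$ is the class of $e(C_\mu-O)$ plus a vertical divisor. Up to multiples of $f$, the vertical divisor does not depend on $\nu$ either. Suppose that $\mu$ violates the condition under consideration. Then (\ref{e:AJ}) gives
$$e\,h(\tau(\mu),\mu)\in g(\tau(\mu))+\Pi_{\tau(\mu)}\,,$$
where $g$ is a holomorphic function on $T$ depending only on the condition; in case (b), $g=0$. Let $\Phi(\mu),\Psi(\mu)\in\R^2$ be the coordinates of $e\,h(\tau(\mu),\mu)$ and $g(\tau(\mu))$ in the basis $p_1,p_2$. These are real analytic maps on $\K$, homogeneous of degrees $1$ and $0$ respectively, and violation of the condition implies
\begin{equation}\label{e:int}
\Phi(\mu)-\Psi(\mu)\in\Z^2\,.
\end{equation}

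\begin{lemma}\label{nonlinear}
The map $\Phi$ is not linear.
\end{lemma}
\begin{proof}
Suppose that $\Phi=e\,(\phi_1,\phi_2)$ with $\phi_i\in M_\R^\vee$. Then
$$\eta_\tau=h(\tau,\cdot)-p_1(\tau)\phi_1-p_2(\tau)\phi_2\in M_\C^\vee\simeq M_\C$$
is holomorphic in $\tau$. By Proposition \ref{cone} it is orthogonal to the $(1,1)$-part of $M$ for all $\tau$ in an open set, to which we restrict. Thus $\eta=\eta^{2,0}+\eta^{0,2}$. The $(1,1)$-part of the equation $\nabla_{\bar v}\eta=0$ says that $\kappa(v)\lrcorner\,\overline{\eta^{0,2}}=0$ for all $v$. As some $q_\mu$ is nondegenerate, $\eta^{0,2}=0$.

We may therefore replace $w_\tau$ by $w_\tau-\eta_\tau$, which has the same residues. The group $H_2(Y\setminus F,\Q)$ is spanned by $z(M)$, by $H^1(F,\Z)$, and by fibre components. On the first two the periods of $w_\tau$ are now constant combinations of $p_1(\tau)$ and $p_2(\tau)$, and on fibre components they vanish. So the class $[w_\tau]\in H^2(Y\setminus F,\C)$ stays in a fixed subspace of dimension at most two. At a given point of $T$ there is then a subspace $V$ of codimension at most two in the tangent space such that $\nabla_v[w]=0$ for $v\in V$.

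We claim that
\begin{equation}\label{e:van}
\kappa(v)\lrcorner\, w=0\quad\text{in } H^1(Y\setminus F,\Omega^1_Y)\qquad\text{for }v\in V\,.
\end{equation}
Blow up $Y$, simultaneously over $T$, so that the pullback $F'$ of $F$ has normal crossing support $D$. The complex $\mathcal A^\bullet=\Omega^\bullet(\log D)(F')$ computes $H^\bullet(Y\setminus F,\C)$ \cite[\S2]{EV}. Differentiating $w$ along local lifts of $v$ tangent to $D$, we represent $\nabla_v[w]$ by an element of $\mathbb H^2(\mathcal A^{\ge1})$, whose image in $H^1(\mathcal A^1)$ restricts to $\kappa(v)\lrcorner\, w$. The kernel of $\mathbb H^2(\mathcal A^{\ge1})\to\mathbb H^2(\mathcal A^\bullet)$ is a quotient of $H^1(\mathcal A^0)=H^1(Y,\Oc(F))$. If $F$ consists of $c\le2$ fibres, this group is an extension of $H^0(\PP^1,\Oc(c-d))$ by $H^1(\PP^1,\Oc(c))$, so it vanishes. This proves (\ref{e:van}).

By Lemma \ref{local}, $v(r)w(r)=0$ for all $v\in V$ and all critical points $r\notin\rho(F)$. There are at least $d+3$ such points. But $w$ is a nonzero polynomial of degree at most $d$, and $V\subset H^0(\Oc(d-2))$ has at most two base points, since $d\ge4$. This is a contradiction.
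\end{proof}

\begin{proof}[Proof of Theorem \ref{realize}]
By Lemma \ref{rigid} it suffices to find a good $\mu\in\K\cap(\sigma_M+\ell M)$. We use second differences, in the spirit of Jarn\'\i k's work on lattice points on convex curves \cite{J}.

Let $\Phi_1,\dots,\Phi_N$ be the maps attached to the conditions in (a) and (b). They are real analytic, homogeneous of degree one, and not linear. So there are $\mu_1\in\K$ and $\epsilon\in\ell M$ such that the second derivatives $D^2\Phi_a(\mu_1)(\epsilon,\epsilon)$ are nonzero for all $a$. For large $t$, choose $\mu_t\in\sigma_M+\ell M$ at bounded distance from $t\mu_1$. The $2N+1$ points $\mu_t+k\epsilon$, with $0\le k\le2N$, lie in $\K$.

If none of them is good, three of them, with indices $k_1<k_2<k_3$, violate the same condition. Write $H(k)=(\Phi_a-\Psi_a)(\mu_t+k\epsilon)$ for that condition. By (\ref{e:int}), the vector
$$(k_3-k_2)H(k_1)-(k_3-k_1)H(k_2)+(k_2-k_1)H(k_3)$$
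is integral. By Taylor's formula and homogeneity it equals
$$\frac{(k_2-k_1)(k_3-k_1)(k_3-k_2)}{2t}\,D^2\Phi_a(\mu_1)(\epsilon,\epsilon)+O(t^{-2})\,.$$
For large $t$ this is nonzero and of norm less than one, which is absurd.
\end{proof}

\section{Generation of the second homology group}
Let $\mathcal G\subset H_2(\Xo,\Z)$ be the subgroup generated by the classes $\iota_*\sigma$, for all admissible curves and all numerical sections. We want to show that $\mathcal G=H_2(\Xo,\Z)$.

The zero sections over the basic admissible curves show that
\begin{equation}\label{e:zero}
o_*H_2(\Bo,\Z)\subset\mathcal G\,.
\end{equation}
We now fix one basic admissible curve $\gamma$, with its surface $\iota\colon Y\to\Xo$. We write $P=\gamma^{-1}(U)$ and $Y_P=\rho^{-1}(P)$.

\begin{lemma}\label{lefschetz}
$H_2(\Xo,\Z)=o_*H_2(\Bo,\Z)+\iota_*H_2(Y,\Z)$.
\end{lemma}
\begin{proof}
We use cohomology with coefficients in $\Z/\ell$, with $\ell$ prime. It suffices to show that a class $\alpha\in H^2(\Xo)$ with $o^*\alpha=0$ and $\iota^*\alpha=0$ is zero.

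The class $\alpha$ vanishes on the smooth fibres, so it defines an element of $H^1(U,R^1\pi_*\Z/\ell)$. By (\ref{e:pi1}) this group injects into the corresponding group for $P$, so the element is zero. Hence $\alpha|_{X_U}$ comes from $U$, and it vanishes because $o^*\alpha=0$. Thus $\alpha=\sum c_D[D]$, where $D$ runs over the components of $\pi^{-1}(\Delta)$.

As $\iota^*\alpha=0$, the $c_D$ are the residues of a class $\beta\in H^1(Y_P)$. By (\ref{e:pi1}) and the existence of the section, $\beta$ is the sum of a class from $X_U$ and a class from $P$. We may subtract from the $c_D$ the residues of the first summand, without changing $\alpha$. So we may assume that $\beta$ comes from $P$. Since $\gamma$ meets every component of $\Delta$, the $c_D$ over each component are then proportional to the multiplicities. Therefore $\alpha$ comes from $\Bo$, and $o^*\alpha=0$ gives $\alpha=0$.
\end{proof}

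The next lemma is the place where tangencies with the discriminant are needed.

\begin{lemma}\label{vertical}
If $b\in\Delta$ lies on $\gamma$, the class of every component $\Theta$ of $\pi^{-1}(b)$ belongs to $\mathcal G$.
\end{lemma}
\begin{proof}
Let $B'$ be a small bidisc around $b$, with coordinates $(t,z)$ and $\Delta=\{t=0\}$. The normalization of $\Theta$ is a sphere in $\pi^{-1}(B')$. Perturb it, as a differentiable map, so that it meets $\pi^{-1}(\Delta)$ transversally and only at regular points. Choose a circle on the sphere separating the positive intersection points from the negative ones. We obtain two discs $p,q$ in $\pi^{-1}(B')$ with the same boundary loop $\beta\subset X_U$, such that
$$[p-q]=[\Theta]\,,$$
and both discs meet $\pi^{-1}(\Delta)$ positively. The multiplicities of their intersection points give two partitions $\underline p,\underline q$ of the winding number $n$ of $t\circ\pi\circ\beta$. We have $n\ge1$, because $\pi^{-1}(B'\setminus\Delta)$ is aspherical and $[\Theta]\neq0$ in $\pi^{-1}(B')$.

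Let $\mathcal V$ be the local system on $U$ formed by the groups $H_1(E,\Z)$ of the fibres. Its group of coinvariants $H_0(U,\mathcal V)$ is finite, since $j$ is not constant. Let $k$ be its order, and take $\gamma_0$ as in Lemma \ref{supply} for these $n$ and $k$. Choose small discs $D_i$ around the points $y_i$. Choose admissible curves $\gamma',\gamma''$ close to $\gamma_0$, such that $\gamma'$ has contact orders $\underline p$ in every $D_i$, while $\gamma''$ has contact orders $\underline q$ in $D_1$ and $\underline p$ in the other discs.

We construct a continuous lift of $\gamma_0$ outside the discs $D_i$. Near the remaining points of $\gamma_0^{-1}(\Delta)$ we take the zero section. On $\partial D_i$ we take the lift obtained from $\beta$ by following a homotopy in $B'\setminus\Delta$ from $\pi\circ\beta$ to $\gamma_0|_{\partial D_i}$. On the remaining surface with boundary $P_0$ we have a torus bundle, and the only obstruction to extending the lift lies in
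$$H^2(P_0,\partial P_0;\gamma_0^*\mathcal V)\simeq H_0(P_0,\gamma_0^*\mathcal V)\simeq H_0(U,\mathcal V)\,,$$
where the last isomorphism comes from (\ref{e:pi1}). The zero section splits $H_1(X_U,\Z)$ as $H_1(U,\Z)\oplus H_0(U,\mathcal V)$, and the obstruction is, up to sign, the sum of the second components of the boundary loops. It is therefore $k$ times the second component of $\beta$, and so vanishes.

We complete this lift to a sphere $s'$ by inserting $p$ in every $D_i$. We complete it to a sphere $s''$ by inserting $q$ in $D_1$ and $p$ in the other discs. Then $[s']-[s'']=[\Theta]$.

The map $\pi\circ s'$ is homotopic to $\gamma'$ through maps which meet $\Delta$ in the same number of points, with the same winding numbers. Outside the $D_i$ this holds because $\gamma'$ is close to $\gamma_0$. Inside $D_i$ we first match the intersection points by an isotopy. The quotient of the two $t$-coordinates then has a continuous logarithm away from these points, and we interpolate linearly both this logarithm and the $z$-coordinates.

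This homotopy lifts to $\Xo$, starting from $s'$, in such a way that the points over $\Delta$ stay regular. Indeed $\pi$ is a fibre bundle over $U$, the regular points form a fibre bundle over $\Delta$, and in the chart (\ref{e:local}) a function $t$ with winding number $m$ has a continuous $m$-th root. At the end we obtain a lift of $\gamma'$ as in Lemma \ref{numerical}(3), so $[s']\in\mathcal G$. In the same way $[s'']\in\mathcal G$.
\end{proof}

\begin{thm}\label{main}
Let $X$ be a smooth, projective, simply connected threefold with trivial canonical bundle, having a non-isotrivial elliptic fibration with a rational section. For every closed algebraic subset $A\subset X$ of dimension at most one, the classes of the $(-1,-1)$-curves in $X\setminus A$ generate $H_2(X,\Z)$. Moreover, $H_2(X,\Z)$ is generated by finitely many such curves which are pairwise disjoint.
\end{thm}
\begin{proof}
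Transfer $A$ to $\Xo$, and add to it the locus where $\Xo\dashrightarrow X$ is not an open immersion. It is then enough to prove the first assertion for $\Xo$.

Lemmas \ref{numerical}(2) and \ref{vertical} give $\iota_*H_2(Y,\Z)\subset\mathcal G$. By (\ref{e:zero}) and Lemma \ref{lefschetz}, $\mathcal G=H_2(\Xo,\Z)$. Theorem \ref{realize} now shows that the $(-1,-1)$-curves in $\Xo\setminus A$ generate $H_2(\Xo,\Z)$ modulo every prime. As the group is finitely generated, they generate it.

If some disjoint curves in $X\setminus A$ generate a proper subgroup, we add them to $A$. The first assertion gives a further curve, disjoint from them, whose class lies outside that subgroup. This process stops, because $H_2(X,\Z)$ is noetherian.
\end{proof}

\section{Conifold transitions}
We recall two results.

\smallskip
(a) Let $C_1,\dots,C_r$ be disjoint $(-1,-1)$-curves on a simply connected projective Calabi--Yau threefold $X$. Suppose that their classes span $H_2(X,\C)$ and satisfy a linear relation with all coefficients nonzero. Then the nodal space obtained by contracting them can be smoothed to a compact complex manifold $X_t$ with trivial canonical bundle \cite{F1,F2,T}. Differentiably, $X_t$ is obtained by replacing a neighbourhood $S^2\times D^4$ of each curve by $D^3\times S^3$. It is simply connected, and
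$$H_2(X_t,\Z)=H_2(X,\Z)\Big/\sum\Z\,[C_i]\,,\qquad \chi(X_t)=\chi(X)-2r\,.$$

\smallskip
(b) A closed $2$-connected $6$-manifold is diffeomorphic to $S^6$ or to a connected sum of copies of $S^3\times S^3$ \cite{W}.

\begin{thm}\label{reid}
Let $X$ be as in Theorem \ref{main}. For every sufficiently large $k$ there is a conifold transition from $X$ to a complex manifold with trivial canonical bundle which is diffeomorphic to the connected sum of $k$ copies of $S^3\times S^3$.
\end{thm}
\begin{proof}
By Theorem \ref{main} we can choose two generating sets of $(-1,-1)$-curves, and then any number of further $(-1,-1)$-curves, all pairwise disjoint. Each of the resulting $r$ classes is a combination of the others. So a general linear relation among them has all its coefficients nonzero, and (a) applies. The manifold $X_t$ is $2$-connected. By (b) it is a connected sum of
$$k=r+1+h^{2,1}(X)-h^{1,1}(X)$$
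copies of $S^3\times S^3$, and $r$ can be any sufficiently large integer.
\end{proof}

\smallskip
{\it Conclusions.} Any finitely many of the threefolds considered here are thus joined, each by a single conifold transition, to complex structures on one and the same differentiable manifold. Reid also speculated that these complex structures form an irreducible family; we prove nothing about this second part of his proposal. The non-constancy of $j$ is essential for Lemma \ref{local}, and the section is used throughout, so that isotrivial fibrations and genus one fibrations without a section are not covered.

\section{Appendix}
We prove Proposition \ref{model}. Since $X$ is smooth, $\Omega$ has nonnegative order along every divisorial valuation of $\C(X)$, and the valuations of order zero are exactly the prime divisors of $X$.

On any smooth projective model $B$ of $S$, the generic fibre has a Weierstrass equation which is minimal along every curve, with $a_i\in H^0(B,iL)$ for a line bundle $L$. The Weierstrass model $p\colon W\to B$ is normal and Gorenstein, with integral fibres and $K_W=p^*(K_B+L)$. It has canonical singularities over the generic point of each curve. We have $\operatorname{div}\Omega=p^*D$ for an effective divisor $D\sim K_B+L$.

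Take first for $B$ the minimal resolution of $S$. Every curve of $S$ is dominated by a divisor of $X$, along which $\Omega$ does not vanish. So $D$ is exceptional over $S$. For general $c$, the divisor $Q=\frac1{12}\operatorname{div}(a_4^3+c\,a_6^2)$ has coefficients smaller than $1$, by minimality and Bertini's theorem. Now $D-Q\equiv K_B$ is nef over $S$, and $Q-D$ has effective image in $S$. The negativity lemma \cite[3.39]{KM} gives $D\le Q$. Hence $D=0$ and $L=-K_B$. Since $j$ is not constant, $-12K_B$ is effective and nonzero. As $q(B)\le q(X)=0$, the surface $B$ is rational by Castelnuovo's criterion.

Suppose that $\ord_ba_4\ge4$ and $\ord_ba_6\ge6$ at some point $b$. Blow it up, with exceptional curve $E$. Then $L$ is replaced by $L-hE$ with $h\ge1$, and $D$ by $(1-h)E$. Since this divisor is effective, $h=1$, and $L=-K_B$ still holds. The new divisor $p^{-1}(E)$ has order zero for $\Omega$. So it is one of the finitely many divisors of $X$ contracted by the map to the first Weierstrass model. After finitely many steps no such point $b$ remains.

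Outside a finite set of $B$, the minimal resolutions of the transversal Du Val singularities give a crepant resolution $\Xo$ with one-dimensional fibres. Every prime divisor of $\Xo$ is a divisor of $X$. Conversely, a prime divisor $R$ of $X$ whose centre on $B$ is not a point is a divisor of $\Xo$.

It remains to exclude that the centre of $R$ is a point $b$. The Weierstrass equation stays minimal at $b$ on a general smooth curve $H$ through $b$, so $p^{-1}(H)$ has Du Val singularities there. By inversion of adjunction \cite[5.50]{KM}, the pair $(W,p^{-1}(H))$ is purely log terminal near $p^{-1}(b)$. The discrepancy of $R$ for this pair is then an integer greater than $-1$. Thus $\ord_R\Omega\ge\ord_R(p^*H)\ge1$, a contradiction. So $X$ and $\Xo$ are isomorphic in codimension one. \qed

\end{document}
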